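\documentclass[letterpaper]{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\Rn}{{\mathbb R}^n}
\newcommand{\bra}[2]{\langle#1,#2\rangle}
\newcommand{\toto}{\rightrightarrows}
\newcommand{\eps}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\intr}{\operatorname{int}}
\newcommand{\dist}{\operatorname{dist}}

\title{Monotone multifunctions as summands of subdifferentials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}\noindent
We prove that every maximally monotone multifunction $S$ on $\Rn$ is, on the interior of its domain, a summand of a subdifferential: there exist a convex function $f$ and a monotone multifunction $T$ such that $S+T=\partial f$. If the range of $S$ lies in a compact convex set $K$ then the range of $\partial f$ can be made to lie in $nK$, and the constant $n$ is best possible. We deduce that monotone multifunctions on $\Rn$ have the same singular sets as convex functions: the points at which the value has dimension at least $k$ lie on countably many d.c.\ surfaces of codimension $k$. This closes the gap between two theorems of Zaj\'\i\v cek from 1978 and 1979. We also deduce that a function is a difference of convex functions whenever its gradient is a difference of monotone maps. Using a nonlinear version of the tail operator, we show that these results fail in every infinite dimensional separable Banach space, even for quasidense multifunctions.
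\end{abstract}

\section{Introduction}
There are two parts to this paper. Sections~\ref{DOMsec}--\ref{SINGsec} are about finite dimensional spaces. We show there that a monotone multifunction can be completed to a subdifferential by adding a second monotone multifunction, and we use this to determine the sets on which a monotone multifunction can be multivalued. Sections~\ref{TAILsec} and \ref{INFsec} are about a nonlinear version of the tail operator. It shows that the constant in the first part is exact, and that the results of the first part characterize the finite dimensional spaces among the separable ones.

Our starting point is Simons, \cite{SIMONS}, and the question behind it: which properties of subdifferentials are really consequences of monotonicity? Simons isolates the closed, monotone, quasidense multifunctions, shows that they include the subdifferentials, and proves a sum theorem and a Br{\o}ndsted--Rockafellar theorem for them. The recent counterexamples of Yang, \cite{YANG}, and Bo\c t, \cite{BOT}, show that the sum theorem does need some such restriction. On the other hand, on a reflexive space quasidensity is automatic for maximally monotone multifunctions (\cite[Theorem~7.4(b)]{SIMONS}). It therefore gives no access to those finer properties of $\partial f$ whose proofs use the values of $f$.

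Theorem~\ref{MAINthm} gives access to them in finite dimensions. It says that if $S\colon\Rn\toto\Rn$ is maximally monotone and its range lies in a compact convex set $K$, then
\[S+T=\partial f,\]
where $T$ is maximally monotone, $f$ is convex, and the range of $\partial f$ lies in $nK$. Theorem~\ref{OPENthm} is the corresponding result for unbounded $S$. For a linear map one can complete $S$ by adding its transpose, but there is no such operation on nonlinear maps. The closest earlier result that we know goes in the opposite direction. Asplund, \cite{ASPLUND}, writes $S$ as the sum of a subdifferential and an ``acyclic'' remainder (see also Borwein--Wiersma, \cite{BW}). That decomposition bounds $S$ from below by a subdifferential, which may be zero, while ours bounds $S$ from above. In contrast with the Fitzpatrick function, \cite{FITZ}, which is defined on $\Rn\times\Rn$, our function $f$ is defined on $\Rn$ itself.

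The main application is in Section~\ref{SINGsec}. Write $\Sigma_k(S)$ for the set of points at which the value of $S$ has dimension at least $k$. Zaj\'\i\v cek proved in \cite{Z78} that, if $S$ is monotone on a separable Banach space, then $\Sigma_k(S)$ lies on countably many Lipschitz surfaces of codimension $k$. See also Alberti--Ambrosio, \cite{AA}, for $\Rn$. For subdifferentials he found the exact answer in \cite{Z79}: the right surfaces are the much more special graphs of differences of convex functions, or ``d.c.\ surfaces''. Vesel\'y, \cite{VES}, obtained additional regularity along lines for the surfaces in the monotone case, which settles the case of the plane. To our knowledge, it has remained open whether d.c.\ surfaces suffice for monotone multifunctions in dimension three or more. Theorem~\ref{SINGthm} shows that they do, in every finite dimension and every codimension. Corollary~\ref{RECTcor} then extends Alberti's $C^2$--rectifiability theorem, \cite{ALBERTI}, from subdifferentials to monotone multifunctions. Another application is the criterion for d.c.\ functions in Corollary~\ref{DCcor}.

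The proof of Theorem~\ref{MAINthm} has two steps. A separation argument reduces it to a family of scalar inequalities, and Lemma~\ref{KEYlem} establishes each of these with a potential from optimal transport. The scheme of duality followed by a Monge--Amp\`ere equation and the Cauchy--Schwarz inequality comes from K\"ahler geometry, where it was developed by Chiose, \cite{CHIOSE}, Xiao, \cite{XIAO}, and Popovici, \cite{POP}. Lehmann and Xiao, \cite{LX}, carried it over to mixed volumes of convex bodies. What makes it applicable here is that the composition of a monotone map with the gradient of a convex function has nonnegative divergence, although it need not be monotone.

We now describe the second part. The tail operator of \cite[Example~7.10]{SIMONS} is a triangular matrix whose symmetric part dominates a large matrix of rank one. In Lemma~\ref{TAILlem}, we make it, up to changes of sign and a diagonal term, the derivative of a map that is close to the identity on the unit ball. Theorem~\ref{SHARPthm} deduces that the constant $n$ cannot be improved. In Theorem~\ref{INFthm}, we construct on every infinite dimensional separable space a closed, monotone, quasidense multifunction that is multivalued on a $C^1$ hypersurface which cannot be covered by countably many d.c.\ hypersurfaces. Theorem~\ref{CHARthm} combines the two parts.

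\section{Domination}\label{DOMsec}
We first fix notation and state the known facts that we shall need.

\begin{definition}
Let $E$ be a nonzero real Banach space and $S\colon E\toto E^*$. We write $G(S)$, $D(S)$ and $R(S)$ for the graph, domain and range of $S$. We say that $S$ is \emph{monotone} if $\bra{x-y}{x^*-y^*}\ge0$ for all $(x,x^*),(y,y^*)\in G(S)$, and \emph{maximally monotone} if, in addition, it has no proper monotone extension. A real function on an open convex set is \emph{d.c.}\ if it is the difference of two continuous convex functions.

We identify $\Rn$ with its dual and write $|\cdot|$ for the Euclidean norm. Since monotonicity and convexity do not depend on the norm, the results of Sections~\ref{DOMsec}--\ref{SINGsec} apply to every $n$--dimensional space. We fix a smooth probability density $\rho$ supported in the unit ball, and write $u_\eps$ for the convolution of a function $u$ with $\eps^{-n}\rho(\cdot/\eps)$.
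\end{definition}

Let $S\colon\Rn\toto\Rn$ be maximally monotone. Then $G(S)$ is closed, and $\intr D(S)$ is convex and equal to $\intr\overline{D(S)}$. On this open set, $S$ is locally bounded, has compact convex values, and is almost everywhere single--valued. (See \cite[Chapter~12]{RW}.) We write $v_S$ for the resulting locally bounded measurable function, defined almost everywhere on $\intr D(S)$.

We use Alexandrov's theorem in the following form (see \cite{ACH}). A convex function $w\colon\Rn\to\RR$ is \emph{twice differentiable} at almost every $x$. This means that $w$ is differentiable at $x$, and there is a symmetric positive semidefinite matrix $\nabla^2w(x)$ such that
\begin{equation}\label{ALEX1}
\sup\big\{|p-\nabla w(x)-\nabla^2w(x)h|\colon p\in\partial w(x+h)\big\}=o(|h|)\quad(h\to0).
\end{equation}
Convolving this expansion with the mollifier and with its gradient, we see that, at such a point,
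\begin{equation}\label{ALEX2}
\nabla w_\eps(x)\to\nabla w(x)\quad\hbox{and}\quad\nabla^2w_\eps(x)\to\nabla^2w(x)\quad(\eps\to0).
\end{equation}

\begin{lemma}[Extensions with the same range]\label{DFlem}
Let $K\subset\Rn$ be nonempty, compact and convex, and $S_0\colon\Rn\toto\Rn$ be monotone with $R(S_0)\subset K$. Then $S_0$ has a maximally monotone extension $S$ such that $D(S)=\Rn$ and $R(S)\subset K$.
\end{lemma}
\begin{proof}
The Debrunner--Flor theorem, \cite{DF}, says that if $M\subset\Rn\times K$ is monotone and $x\in\Rn$ then $M\cup\{(x,x^*)\}$ is monotone for some $x^*\in K$. So Zorn's lemma gives a monotone extension $S_1$ of $S_0$ with $D(S_1)=\Rn$ and $R(S_1)\subset K$. Let $S$ be a maximally monotone extension of $S_1$, and $x^*\in Sx$. For every $h$, comparison with an element of $S_1(x+h)$ gives $\bra{h}{x^*}\le\max\bra hK$. Thus $x^*\in K$.
\end{proof}

\begin{definition}\label{DOMdef}
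Let $S\colon\Rn\toto\Rn$ be maximally monotone, $U$ be an open subset of $D(S)$ and $f\colon U\to\RR$ be continuous. We say that $f$ \emph{dominates} $S$ on $U$ if, for all $h\in\Rn$,
\[\partial_h^2f\ge\partial_h\bra h{v_S}\quad\hbox{in the sense of distributions on }U.\]
This is a local property, and it is preserved when a convex function is added to $f$.
\end{definition}

Lemma~\ref{SUMlem} will be used in Theorems~\ref{MAINthm} and \ref{OPENthm}.

\begin{lemma}[From domination to summands]\label{SUMlem}
Suppose, in Definition~\ref{DOMdef}, that $U$ is nonempty and convex, $f$ is convex, and $f$ dominates $S$ on $U$. Then there exists a maximally monotone $T\colon\Rn\toto\Rn$ such that $Sx+Tx=\partial f(x)$ for all $x\in U$.
\end{lemma}
\begin{proof}
Let $u:=\nabla f-v_S$. On the convex set $\{x\colon\dist(x,\Rn\setminus U)>\eps\}$, we have $\bra h{u_\eps'(x)h}\ge0$ for all $h$, and so $u_\eps$ is monotone there. Let $N$ be the set of those $x\in U$ at which $f$ is differentiable, $S$ is single--valued and $u_\eps(x)\to u(x)$. Then $N$ has full measure in $U$, and $u|_N$ is monotone. Let $T$ be a maximally monotone extension of $u|_N$. Since $N$ is dense in $U$, $U\subset\intr D(T)$.

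On $U$, both $\partial f$ and $S+T$ are monotone and locally bounded, with closed graphs and nonempty compact convex values. Denote them by $S_1$ and $S_2$, in either order, and let $x\in U$, $x^*\in S_1x$ and $h\in\Rn$. Choose $t_j\downarrow0$ and $h_j\to h$ such that $x_j:=x+t_jh_j\in N$. Since $\nabla f(x_j)\in S_1x_j$, we have $\bra{h_j}{\nabla f(x_j)-x^*}\ge0$. Since $\nabla f(x_j)\in S_2x_j$, this sequence has a cluster point in $S_2x$. Consequently, $\bra h{x^*}\le\max\bra h{S_2x}$. As $h$ is arbitrary, $x^*\in S_2x$.
\end{proof}

\section{The summand theorem}\label{MAINsec}
Let $\mathcal P$ be the convex cone of all smooth, compactly supported maps $\sigma$ from $\Rn$ into the symmetric positive semidefinite $n\times n$ matrices. If $f\colon\Rn\to\RR$ is continuous and $v\colon\Rn\to\Rn$ is bounded and measurable, we write
\[a(f,\sigma):=\int f\sum_{i,j}\partial_i\partial_j\sigma_{ij}\,dx\quad\hbox{and}\quad b(v,\sigma):=-\int\sum_{i,j}v_i\,\partial_j\sigma_{ij}\,dx.\]
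When $f$ and $v$ are smooth, these are $\int\tr(\sigma\nabla^2f)\,dx$ and $\int\tr(\sigma v')\,dx$.

We shall use Brenier's theorem (\cite{BRENIER}, \cite{MCCANN}): \emph{if $\nu$ and $\mu$ are compactly supported probability measures on $\Rn$ and $\nu$ is absolutely continuous, then there is a convex function whose gradient pushes $\nu$ forward to $\mu$.} Lemma~\ref{KEYlem} is the heart of the paper. Note that its function $w$ is allowed to depend on $\sigma$.

\begin{lemma}[A transport inequality]\label{KEYlem}
Let $K\subset\Rn$ be compact and convex with nonempty interior, $v\colon\Rn\to K$ be smooth and monotone, and $\sigma\in\mathcal P$. Then there exists a convex function $w\colon\Rn\to\RR$ such that
\[R(\partial w)\subset K\quad\hbox{and}\quad b(v,\sigma)\le n\,a(w,\sigma).\]
\end{lemma}
\begin{proof}
Let $A(x)$ be the symmetric part of $v'(x)$. It is positive semidefinite, so $\tr(A\sigma)\ge0$. Let $m:=b(v,\sigma)=\int\tr(A\sigma)\,dx$. If $m=0$ then any linear function with gradient in $K$ will do, so suppose that $m>0$.

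Let $\mu$ be the probability measure with density $\tr(A\sigma)/m$, and $\nu$ be normalized Lebesgue measure on $K$. Brenier's theorem gives a convex function $\psi$ such that $\nabla\psi$ pushes $\nu$ forward to $\mu$. Since $\mu$ has compact support, $\psi$ is Lipschitz on $\intr K$, and so we may take it to be finite and convex on all of $\Rn$. Define
\[w(x):=\max_{p\in K}\big[\bra xp-\psi(p)\big]\qquad(x\in\Rn).\]
Then $w$ is finite and convex, $R(\partial w)\subset K$, and
\begin{equation}\label{KEY1}
p\in K\hbox{ and }x\in\partial\psi(p)\quad\Longrightarrow\quad p\in\partial w(x).
\end{equation}

Both $\nu$ and $\mu$ are absolutely continuous. So $\nu$--almost every $p$ has the following properties: $p\in\intr K$, $\psi$ is twice differentiable at $p$, $w$ is twice differentiable at $x:=\nabla\psi(p)$, and $\tr(A\sigma)(x)>0$. Fix such a $p$, and let $B:=\nabla^2w(x)$ and $C:=\nabla^2\psi(p)$. For small $q$, choose $x_q\in\partial\psi(p+q)$. From \eqref{ALEX1}, $x_q=x+Cq+o(|q|)$. From \eqref{KEY1}, $p=\nabla w(x)$ and $p+q\in\partial w(x_q)$, and so another application of \eqref{ALEX1} gives $q=BCq+o(|q|)$. Thus $B$ is positive definite and $C=B^{-1}$.

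If $X$ and $Y$ are positive semidefinite then $\tr(XY)\le\tr X\,\tr Y$. Taking $X:=B^{-1/2}A(x)B^{-1/2}$ and $Y:=B^{1/2}\sigma(x)B^{1/2}$, we obtain $\tr(A\sigma)(x)\le\tr(A(x)C)\,\tr(\sigma(x)B)$. In other words, $\alpha\beta\ge1$ $\nu$--almost everywhere, where
\[\alpha:=\tr\big[(A\circ\nabla\psi)\nabla^2\psi\big]\quad\hbox{and}\quad\beta:=\frac{\tr(\sigma\nabla^2w)}{\tr(A\sigma)}\circ\nabla\psi.\]
The Cauchy--Schwarz inequality now gives
\begin{equation}\label{KEY2}
1\le\int\alpha\,d\nu\int\beta\,d\nu.
\end{equation}

We estimate the two factors. From the choice of $\mu$, \eqref{ALEX2} and Fatou's lemma,
\begin{equation}\label{KEY3}
m\int\beta\,d\nu\le\int\tr(\sigma\nabla^2w)\,dx\le\liminf_{\eps\to0}a(w_\eps,\sigma)=a(w,\sigma).
\end{equation}
Next, the smooth map $v\circ\nabla\psi_\eps$ takes its values in $K$. Since $\nabla^2\psi_\eps$ is symmetric and positive semidefinite,
\[\operatorname{div}(v\circ\nabla\psi_\eps)=\tr\big[(A\circ\nabla\psi_\eps)\nabla^2\psi_\eps\big]\ge0.\]
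Let $\mathbf n(p)$ be the outer unit normal of $K$ at $p\in\partial K$, where it exists. Then $\bra q{\mathbf n(p)}\le\bra p{\mathbf n(p)}$ for all $q\in K$. Two applications of the divergence theorem give
\[\int_K\operatorname{div}(v\circ\nabla\psi_\eps)\,dp=\int_{\partial K}\bra{v\circ\nabla\psi_\eps}{\mathbf n}\le\int_{\partial K}\bra p{\mathbf n(p)}=n\operatorname{vol}K.\]
Using \eqref{ALEX2} and Fatou's lemma again, $\int\alpha\,d\nu\le n$. Combining this with \eqref{KEY2} and \eqref{KEY3}, $m\le n\,a(w,\sigma)$.
\end{proof}

Our main result follows. It will be used in Theorems~\ref{OPENthm} and \ref{SINGthm}. By Lemma~\ref{DFlem}, every monotone multifunction with range in $K$ has an extension to which it applies.

\begin{theorem}[The summand theorem]\label{MAINthm}
Let $K\subset\Rn$ be compact and convex, and $S\colon\Rn\toto\Rn$ be maximally monotone with $R(S)\subset K$. Then there exist a convex function $f\colon\Rn\to\RR$, which dominates $S$ on $\Rn$, and a maximally monotone $T\colon\Rn\toto\Rn$ such that
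\[S+T=\partial f\quad\hbox{and}\quad R(\partial f)\subset nK.\]
\end{theorem}
\begin{proof}
From Lemma~\ref{DFlem} and maximality, $D(S)=\Rn$. Write $v:=v_S$. Let $\mathcal K$ be the set of convex functions $f\colon\Rn\to\RR$ such that $f(0)=0$ and $R(\partial f)\subset nK$. The last condition says that $f(x+h)-f(x)\le n\max\bra hK$ for all $x$ and $h$. So $\mathcal K$ is convex, and compact for locally uniform convergence. For $\sigma\in\mathcal P$, consider the closed subset
\[\mathcal K_\sigma:=\{f\in\mathcal K\colon a(f,\sigma)\ge b(v,\sigma)\}.\]

We first show that $\mathcal K_\sigma\ne\emptyset$. The map $v_\eps$ is smooth and monotone, with values in $K$. Apply Lemma~\ref{KEYlem} to $v_\eps$ and the closed $\eps$--neighborhood of $K$, and normalize the resulting function $w^\eps$ so that $w^\eps(0)=0$. Along some sequence $\eps\to0$, $nw^\eps$ converges locally uniformly to an element $f$ of $\mathcal K$. Since $b(v_\eps,\sigma)\to b(v,\sigma)$, we have $f\in\mathcal K_\sigma$.

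Now suppose that $\sigma_1,\dots,\sigma_l\in\mathcal P$ and $\bigcap_i\mathcal K_{\sigma_i}=\emptyset$. Then the compact convex set
\[\big\{\big(a(f,\sigma_i)-b(v,\sigma_i)\big)_{1\le i\le l}\colon f\in\mathcal K\big\}\]
is disjoint from $[0,\infty[^{\,l}$. The separation theorem gives $\lambda_1,\dots,\lambda_l\ge0$ such that $\sum_i\lambda_i\big(a(f,\sigma_i)-b(v,\sigma_i)\big)<0$ for all $f\in\mathcal K$. Thus $\mathcal K_\sigma=\emptyset$ for $\sigma:=\sum_i\lambda_i\sigma_i\in\mathcal P$, which we have shown to be impossible.

By compactness, there exists $f\in\bigcap_{\sigma\in\mathcal P}\mathcal K_\sigma$. Taking $\sigma_{ij}:=\eta h_ih_j$, where $h\in\Rn$ and $\eta\ge0$ is a test function, we see that $f$ dominates $S$ on $\Rn$. Lemma~\ref{SUMlem} supplies $T$.
\end{proof}

We remove the assumption of boundedness by a gluing argument of the kind used by Hartman, \cite{HARTMAN}, for d.c.\ functions.

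\begin{theorem}[The unbounded case]\label{OPENthm}
Let $S\colon\Rn\toto\Rn$ be maximally monotone and $U:=\intr D(S)\ne\emptyset$. Then there exist a convex function $f\colon U\to\RR$, which dominates $S$ on $U$, and a maximally monotone $T$ such that $Sx+Tx=\partial f(x)$ for all $x\in U$.
\end{theorem}
\begin{proof}
Write $U=\bigcup_{j\ge1}C_j$, where the sets $C_j$ are nonempty, compact and convex, and $C_j\subset\intr C_{j+1}$. The restriction of $S$ to $C_{j+1}$ has bounded range. By Lemma~\ref{DFlem}, it has a maximally monotone extension with bounded range, and this extension agrees with $S$ almost everywhere on $C_{j+1}$. So Theorem~\ref{MAINthm} gives a convex function $f_j\colon\Rn\to\RR$ that dominates $S$ on $\intr C_{j+1}$.

For $j\ge3$, let
\[g_j:=f_j-\max f_j(C_{j-2})+M_j\dist(\cdot,C_{j-2}),\]
where $M_j>0$ is so large that $g_j>0$ on $C_{j+1}\setminus\intr C_{j-1}$. Since $g_j\le0$ on $C_{j-2}$, the sum in
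\[f:=f_2+\sum_{j\ge3}\max(g_j,0)\]
is locally finite on $U$, and $f$ is convex on $U$. Now $f-f_2$ is convex on $U$ and, for $j\ge3$, $f-f_j$ is locally convex on $(\intr C_{j+1})\setminus C_{j-1}$. So $f$ dominates $S$ on $\intr C_3$ and on each of the latter open sets. Together these sets cover $U$, and the result follows from Lemma~\ref{SUMlem}.
\end{proof}

\begin{corollary}[A criterion for d.c.\ functions]\label{DCcor}
Let $U\subset\Rn$ be nonempty, open and convex, and $g\colon U\to\RR$ be locally Lipschitz. Then $g$ is d.c.\ if, and only if, there exist monotone maps $v_1,v_2\colon U\to\Rn$ such that $\nabla g=v_1-v_2$ almost everywhere.
\end{corollary}
\begin{proof}
For ``only if'', take selections of the subdifferentials of the two convex functions. For ``if'', apply Theorem~\ref{OPENthm} to a maximally monotone extension of $v_2$. This gives a convex function $f$ on $U$ such that, for all $h$,
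\[\partial_h^2(f+g)\ge\partial_h\bra h{v_2+\nabla g}=\partial_h\bra h{v_1}\ge0\]
in the sense of distributions. Thus $f+g$ is convex, and $g=(f+g)-f$.
\end{proof}

\begin{problem}
The function $f$ of Theorem~\ref{MAINthm} was obtained by separation. Can such a function be given by a formula, for instance in terms of the Fitzpatrick function of $S$?
\end{problem}

\section{Singular sets}\label{SINGsec}
\begin{definition}
Let $S\colon E\toto E^*$ and $k\ge1$. We write $\Sigma_k(S)$ for the set of those $x$ such that $Sx$ contains $k+1$ affinely independent points. In particular, $\Sigma_1(S)$ is the set on which $S$ is multivalued. A \emph{d.c.\ surface of codimension $k$} is a set of the form
\[\Big\{y+\sum_{i=1}^kg_i(y)e_i\colon y\in Y\Big\},\]
where $Y$ is a closed subspace of $E$ of codimension $k$, the vectors $e_1,\dots,e_k$ span a complement of $Y$, and each $g_i$ is the difference of two Lipschitz convex functions on $Y$. If $k=1$ we speak of a \emph{d.c.\ hypersurface}.
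\end{definition}

The next result is due to Zaj\'\i\v cek, \cite{Z79}. It will be used in Theorems~\ref{SINGthm} and \ref{INFthm}.

\begin{theorem}[Singular sets of convex functions]\label{ZAJthm}
Suppose either that $E$ is separable and $k=1$, or that $E=\Rn$ and $1\le k\le n$. Then a subset of $E$ is contained in $\Sigma_k(\partial f)$ for some continuous convex $f\colon E\to\RR$ if, and only if, it can be covered by countably many d.c.\ surfaces of codimension $k$.
\end{theorem}

There is no assumption of maximality, or on the domain, in the following theorem.

\begin{theorem}[Singular sets of monotone multifunctions]\label{SINGthm}
Let $S\colon\Rn\toto\Rn$ be monotone. Then there exists a Lipschitz convex function $f\colon\Rn\to\RR$ such that
\begin{equation}\label{SING1}
\Sigma_k(S)\subset\Sigma_k(\partial f)\qquad(1\le k\le n).
\end{equation}
Consequently, for $M\subset\Rn$ and $1\le k\le n$, {\rm(a)--(c)} are equivalent:
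\par\noindent{\rm(a)}\enspace $M$ is contained in the set $\Sigma_k$ of some monotone multifunction.
\par\noindent{\rm(b)}\enspace $M$ is contained in the set $\Sigma_k$ of the subdifferential of some finite convex function.
\par\noindent{\rm(c)}\enspace $M$ can be covered by countably many d.c.\ surfaces of codimension $k$.
\end{theorem}
\begin{proof}
For $j\ge1$, let $K_j$ be the closed ball with center $0$ and radius $j$. By Lemma~\ref{DFlem}, $x\mapsto Sx\cap K_j$ has a maximally monotone extension $S_j$ with range in $K_j$. Theorem~\ref{MAINthm} gives $S_j+T_j=\partial f_j$, where $f_j$ is convex and $nj$--Lipschitz. Let $f:=\sum_j2^{-j}(f_j-f_j(0))$, a Lipschitz convex function.

Since $f-2^{-j}f_j$ is convex, $\partial f(x)$ contains a translate of $2^{-j}\partial f_j(x)$, and hence a translate of $2^{-j}S_jx$. If $x\in\Sigma_k(S)$ then $x\in\Sigma_k(S_j)$ for large $j$, and so $x\in\Sigma_k(\partial f)$. This proves \eqref{SING1}, and therefore (a)$\Longrightarrow$(b). The converse is trivial, and Theorem~\ref{ZAJthm} gives (b)$\Longleftrightarrow$(c).
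\end{proof}

\begin{corollary}[Rectifiability of class $C^2$]\label{RECTcor}
Let $S\colon\Rn\toto\Rn$ be monotone and $1\le k<n$. Then, apart from a set of $(n-k)$--dimensional Hausdorff measure zero, $\Sigma_k(S)$ is contained in countably many $C^2$ submanifolds of dimension $n-k$.
\end{corollary}
\begin{proof}
Alberti, \cite{ALBERTI}, proved this when $S$ is the subdifferential of a finite convex function. Now apply \eqref{SING1}.
\end{proof}

\section{A nonlinear tail operator}\label{TAILsec}
The tail operator sends a sequence $h$ to the sequence $\big(\sum_{j\ge i}h_j\big)_i$. Its quadratic form is at least $\frac12\big(\sum_ih_i\big)^2$ (see \cite[Example~7.10]{SIMONS}). The same computation is responsible for (b) below. Lemma~\ref{TAILlem} will be used in Theorem~\ref{SHARPthm} and Lemma~\ref{BLOCKlem}. We write
\[\Delta\phi(y,h):=\limsup_{s\downarrow0}\frac{\phi(y+sh)+\phi(y-sh)-2\phi(y)}{s^2}.\]

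\begin{lemma}[Tails at widely separated scales]\label{TAILlem}
Let $n\ge1$ and $0<\eps<1$. Then there exist a smooth map $V\colon\Rn\to\Rn$ and a smooth function $\theta\colon\Rn\to\RR$, the latter with bounded first and second derivatives, such that:
\par\noindent{\rm(a)}\enspace $|V(x)-(1+\eps)x|\le\eps$ for all $x$.
\par\noindent{\rm(b)}\enspace $\bra h{V'(x)h}\ge\bra h{\nabla\theta(x)}^2$ for all $x$ and $h$. In particular, $V$ is monotone.
\par\noindent{\rm(c)}\enspace Let $0<t\le n$, $r>0$, and $\phi$ be a convex function on a closed ball of radius $r$, with Lipschitz constant at most $tr-\eps$. Then there exist an interior point $y$ of the ball and a unit vector $h$ such that
\[\bra h{\nabla\theta(y)}^2=n\quad\hbox{and}\quad\Delta\phi(y,h)\le t+\eps.\]
\end{lemma}
\begin{proof}
Choose a smooth $1$--periodic function $\zeta$ such that $\zeta''\ge-\eps$ on $\RR$ and $\zeta''(0)>n$. This is possible because any smooth $1$--periodic function with mean zero can serve as $\zeta''$. The set $I:=\{s\colon\zeta''(s)>n\}$ is an open neighborhood of the integers. By smoothing a square wave, choose a smooth, odd, $2$--periodic function $\xi$ such that $|\xi|\le1$ on $\RR$ and $|\xi|=1$ outside $I$. Let $\Xi$ be a primitive of $\xi$, which is periodic. For $\lambda>1$, put
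\[\xi_i(x):=\xi(\lambda^ix_i),\qquad\Xi_i(x):=\lambda^{-i}\,\Xi(\lambda^ix_i),\qquad Z(x):=\sum_{i=1}^n\lambda^{-2i}\zeta(\lambda^ix_i),\]
and define
\begin{equation}\label{TAIL1}
\theta:=\sum_{i=1}^n\Xi_i\quad\hbox{and}\quad V_i(x):=(1+\eps)x_i+2\xi_i(x)\sum_{j>i}\Xi_j(x).
\end{equation}
Then $\nabla\theta=(\xi_1,\dots,\xi_n)$. Further, $\partial_jV_i=0$ if $j<i$, $\partial_jV_i=2\xi_i\xi_j$ if $j>i$, and
\[\partial_iV_i=1+\eps+2\xi'(\lambda^ix_i)\sum_{j>i}\lambda^{i-j}\,\Xi(\lambda^jx_j).\]
Fix $\lambda$ so large that (a) holds, $\partial_iV_i\ge1$ for all $i$, and $|\nabla Z|\le\eps/2$. Then
\[\bra h{V'(x)h}\ge\sum_ih_i^2+2\sum_{i<j}\xi_i\xi_jh_ih_j\ge\Big(\sum_i\xi_ih_i\Big)^2,\]
which is (b).

For (c), let $c$ be the center of the ball, and let $y$ maximize $\phi+Z-\frac t2|\cdot-c|^2$ on the ball. The Lipschitz constant of $\phi+Z$ is less than $tr$, so the maximized function increases when a boundary point is moved slightly towards $c$. Thus $y$ is an interior point. From the convexity of $\phi$ and the maximality of $y$, for all $h$,
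\begin{equation}\label{TAIL2}
0\le\Delta\phi(y,h)\le t|h|^2-\sum_i\zeta''(\lambda^iy_i)h_i^2\le(t+\eps)|h|^2.
\end{equation}
Taking $h$ to be the $i$th coordinate vector, $\zeta''(\lambda^iy_i)\le t\le n$. So $\lambda^iy_i\notin I$ and $|\xi_i(y)|=1$. Consequently $|\nabla\theta(y)|^2=n$, and (c) follows from \eqref{TAIL2} with $h:=\nabla\theta(y)/\sqrt n$.
\end{proof}

\begin{theorem}[The constant $n$ is exact]\label{SHARPthm}
Let $K$ be the closed Euclidean unit ball of $\Rn$ and $0\le c<n$. Then there exists a maximally monotone $S$ with $R(S)\subset K$ for which there are no convex $f\colon\Rn\to\RR$ and monotone $T$ such that $S+T=\partial f$ and $R(\partial f)\subset cK$.
\end{theorem}
\begin{proof}
Choose $\eps\in\,]0,1[$ such that $(1+2\eps)c+2\eps<n$, and let $V$ and $\theta$ be as in Lemma~\ref{TAILlem}. Since $|V|\le1+2\eps$ on $K$, Lemma~\ref{DFlem} gives a maximally monotone extension $S$ of $(1+2\eps)^{-1}V|_K$ with $R(S)\subset K$.

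Suppose that $f$ and $T$ exist, and let $\phi:=(1+2\eps)f$. Let $u$ be a selection of $(1+2\eps)T$. Then $u$ is monotone, and $V+u$ is a selection of $\partial\phi$ on $K$. So, for $y\in\intr K$, $h\in\Rn$ and small $s>0$,
\[\phi(y+sh)+\phi(y-sh)-2\phi(y)\ge\int_0^s\bra h{V(y+\tau h)-V(y-\tau h)}\,d\tau.\]
Thus $\Delta\phi(y,h)\ge\bra h{V'(y)h}\ge\bra h{\nabla\theta(y)}^2$. Lemma~\ref{TAILlem}(c), with $r:=1$ and $t:=(1+2\eps)c+\eps$, now gives $n\le t+\eps$, contrary to the choice of $\eps$.
\end{proof}

\section{Infinite dimensional spaces}\label{INFsec}
Until Theorem~\ref{INFthm}, $F$ is an infinite dimensional separable Banach space. We call a map from $F$ into $F^*$ \emph{compact} if it is continuous and sends bounded sets to relatively compact sets.

\begin{definition}
Let $\mathcal C$ be the set of pairs $(g,W)$ such that $g\colon F\to\RR$ is $C^1$, the maps $g',W\colon F\to F^*$ are compact, both $W+g'$ and $W-g'$ are monotone, and
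\[\|(g,W)\|:=|g(0)|+\sup_{x\in F}\frac{\|g'(x)\|+\|W(x)\|}{1+\|x\|}<\infty.\]
Then $\mathcal C$ is a convex cone, and is complete in the metric given by this norm. If $U\subset F$ is an open ball and $M>0$, let $\mathcal D(U,M)$ be the set of functions $g\colon F\to\RR$ for which there exists $\phi\colon U\to[-M,M]$ such that $\phi+g$ and $\phi-g$ are both convex on $U$. This set is convex and symmetric. By Tychonoff's theorem, it is closed under pointwise limits.
\end{definition}

\begin{lemma}\label{BLOCKlem}
For every open ball $U\subset F$ and $M>0$, there exists $(g,W)\in\mathcal C$ such that $\|(g,W)\|\le5$ and $g\notin\mathcal D(U,M)$.
\end{lemma}
\begin{proof}
Let $U$ have center $c$ and radius $r$. Choose $n>6$ such that $16M/r\le nr/16-\frac12$. Let $V$ and $\theta$ be as in Lemma~\ref{TAILlem}, with $\eps:=\frac12$. Choose $\delta\in\,]0,1]$ such that $\delta|\nabla\theta|\le1$ and $\delta\|\nabla^2\theta\|\le1$ on $\Rn$, and let
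\[\gamma_1:=\delta^2\cos(\theta/\delta)\quad\hbox{and}\quad\gamma_2:=\delta^2\sin(\theta/\delta).\]
Then $|\gamma_i|\le1$ and $|\nabla\gamma_i|\le1$. Differentiating twice, for all $y$ and all unit vectors $h$,
\begin{gather}
|\partial_h^2\gamma_i(y)|\le\bra h{\nabla\theta(y)}^2+1\le\bra h{V'(y)h}+1\qquad(i=1,2),\label{BLOCK1}\\
|\partial_h^2\gamma_1(y)|+|\partial_h^2\gamma_2(y)|\ge\bra h{\nabla\theta(y)}^2-2.\label{BLOCK2}
\end{gather}

Dvoretzky's theorem, \cite{DVO}, applied to $F^*$, gives a linear map $J\colon\Rn\to F^*$ such that $\frac12|q|\le\|Jq\|\le|q|$ for all $q$. Define $P\colon F\to\Rn$ by $\bra{Px}q:=\bra x{Jq}$. Then $\|P\|\le1$. The image under $P$ of the open unit ball is a convex set with support function $\|J\cdot\|$, and so it contains the open ball with center $0$ and radius $\frac12$. Put
\[g_i:=\gamma_i\circ P\quad\hbox{and}\quad W(x):=J\big(V(Px)+Px\big).\]
From \eqref{BLOCK1} and Lemma~\ref{TAILlem}(a), $(g_i,W)\in\mathcal C$ and $\|(g_i,W)\|\le5$.

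Suppose that both $g_1$ and $g_2$ belong to $\mathcal D(U,M)$. Adding the two corresponding functions, each of which is convex, we obtain $\phi_0\colon U\to[-2M,2M]$ such that all four functions $\phi_0\pm g_i$ are convex on $U$. For $|y-Pc|<r/2$, let
\[\phi(y):=\inf\{\phi_0(x)\colon x\in U,\ Px=y\}.\]
Then $|\phi|\le2M$, and the four functions $\phi\pm\gamma_i$ are convex, because each is the corresponding infimum for $\phi_0\pm g_i$. In particular $\phi$ is convex, and so it is $(16M/r)$--Lipschitz on the closed ball with center $Pc$ and radius $r/4$. Apply Lemma~\ref{TAILlem}(c) to this ball, with $t:=n/4$. We obtain $y$ and a unit vector $h$ such that $\bra h{\nabla\theta(y)}^2=n$ and
\[|\partial_h^2\gamma_i(y)|\le\Delta\phi(y,h)\le\tfrac n4+\tfrac12\qquad(i=1,2).\]
Now \eqref{BLOCK2} gives $n-2\le\frac n2+1$, which is impossible since $n>6$.
\end{proof}

\begin{theorem}[A nowhere d.c.\ function]\label{NOWHEREthm}
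There exists $(g,W)\in\mathcal C$ such that $g$ is not d.c.\ on any open ball.
\end{theorem}
\begin{proof}
For each $U$ and $M$, the set $\{(g,W)\in\mathcal C\colon g\in\mathcal D(U,M)\}$ is closed in $\mathcal C$. Suppose that it contains all the elements of $\mathcal C$ within distance $\delta>0$ of some $(g_0,W_0)\in\mathcal C$. If $(g,W)\in\mathcal C$ and $\|(g,W)\|\le\delta$ then both pairs $(g_0\pm g,W_0+W)$ are such elements, and so
\[g=\tfrac12(g_0+g)-\tfrac12(g_0-g)\in\mathcal D(U,M).\]
By homogeneity, this contradicts Lemma~\ref{BLOCKlem} with $5M/\delta$ in place of $M$. So the set is nowhere dense.

By Baire's theorem, there exists $(g,W)\in\mathcal C$ such that $g\notin\mathcal D(U,M)$ whenever $U$ belongs to a fixed countable base of balls and $M$ is a positive integer. If $g$ were the difference of two continuous convex functions on a ball, their sum would be bounded on some such $U$, and would place $g$ in some such $\mathcal D(U,M)$.
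\end{proof}

The next lemma converts Theorem~\ref{NOWHEREthm} into a statement about singular sets.

\begin{lemma}\label{GRAPHlem}
Let $g\colon F\to\RR$ be $C^1$ and $f\colon F\times\RR\to\RR$ be continuous and convex. Suppose that the graph of $g$ is contained in $\Sigma_1(\partial f)$. Then $g$ is d.c.\ on some open ball.
\end{lemma}
\begin{proof}
Write $z(x):=(x,g(x))$ and $\varphi:=f\circ z$. The one--sided directional derivative $f'(\cdot\,;\cdot)$ is jointly upper semicontinuous. For each $x$,
\[\omega_x(e):=f'(z(x);e)+f'(z(x);-e)\]
is a continuous seminorm on $F\times\RR$. It is the width of $\partial f(z(x))$ in the direction $e$, so by hypothesis it is not identically zero.

Let $h\in F$. Since $f$ is locally Lipschitz, $\omega_x(z'(x)h)=\varphi'(x;h)+\varphi'(x;-h)$. This is an upper semicontinuous function of $x$. It vanishes almost everywhere on each line parallel to $h$, because $\varphi$ is locally Lipschitz. So it vanishes outside a meager set. Letting $h$ run through a countable dense set, we see that, for all $x$ outside a meager set, $\omega_x$ vanishes on the hyperplane $z'(x)F$. For these $x$, we must have $\omega_x(e_0)>0$, where $e_0:=(0,1)$.

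Consequently, the closed sets
\[\{x\in F\colon f'(z(x);-e_0)\ge-\alpha\hbox{ and }f'(z(x);e_0)\ge\beta\}\qquad(\alpha<\beta\hbox{ rational})\]
cover the complement of a meager set, and one of them contains an open ball $U$. Let $x\in U$. The last coordinates of the elements of $\partial f(z(x))$ fill the interval $[-f'(z(x);-e_0),f'(z(x);e_0)]$, which contains $\alpha$ and $\beta$. So there exists $x^*\in F^*$ such that $(x^*,\alpha)\in\partial f(z(x))$. Then, for all $y\in F$,
\[(\varphi-\alpha g)(y)\ge(\varphi-\alpha g)(x)+\bra{y-x}{x^*}.\]
Thus $\varphi-\alpha g$ has a subgradient at every point of $U$, and is convex on $U$. The same is true of $\varphi-\beta g$. The difference of these two continuous functions is $(\beta-\alpha)g$.
\end{proof}

We recall from \cite[Theorem~6.10 and Lemma~7.3]{SIMONS} that a maximally monotone $S\colon E\toto E^*$ is quasidense exactly when
\begin{equation}\label{QD}
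\inf_{(s,s^*)\in G(S)}\bra{s^*-y^*}{\widehat s-y^{**}}\le0\quad\hbox{for all }(y^*,y^{**})\in E^*\times E^{**},
\end{equation}
where $\widehat s$ is the canonical image of $s$ in $E^{**}$.

\begin{theorem}[A singular set that no convex function has]\label{INFthm}
Let $E$ be an infinite dimensional separable Banach space. Then there exist a maximally monotone, quasidense $S\colon E\toto E^*$ with $D(S)=E$, and a $C^1$ hypersurface $\Gamma\subset\Sigma_1(S)$, with the following properties. There is no continuous convex $f\colon E\to\RR$ such that $\Gamma\subset\Sigma_1(\partial f)$, and $\Gamma$ cannot be covered by countably many d.c.\ hypersurfaces.
\end{theorem}
\begin{proof}
Identify $E$ with $F\times\RR$, where $F$ is a closed hyperplane. Let $(g,W)$ be as in Theorem~\ref{NOWHEREthm}, and $\Gamma$ be the graph of $g$. The two properties of $\Gamma$ follow from Lemma~\ref{GRAPHlem} and Theorem~\ref{ZAJthm}. Define
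\[S_0(x,t):=\big\{(W(x)-\alpha g'(x),\alpha)\colon|\alpha|\le1,\ \alpha(t-g(x))=|t-g(x)|\big\}.\]
Then $D(S_0)=E$ and $\Gamma\subset\Sigma_1(S_0)$.

To see that $S_0$ is monotone, let $z_j^*\in S_0z_j$ correspond to the value $\alpha_j$ of $\alpha$ ($j=0,1$). For $s\in\RR$, write $(x_s,t_s):=(1-s)z_0+sz_1$ and
\[p(s):=\int_0^s\bra{x_1-x_0}{W(x_\tau)}\,d\tau,\qquad q(s):=t_s-g(x_s).\]
Since $W\pm g'$ are monotone, $p+q$ and $p-q$ are convex. So are their maximum, $p+|q|$, and their convex combinations, $p+\alpha_jq$. Now $p+\alpha_jq\le p+|q|$, with equality at $s=j$. Thus $p'(j)+\alpha_jq'(j)=\bra{z_1-z_0}{z_j^*}$ is a subgradient of $p+|q|$ at $j$. It follows that $\bra{z_1-z_0}{z_1^*-z_0^*}\ge0$.

Let $S$ be a maximally monotone extension of $S_0$. It remains to check \eqref{QD}. By Goldstine's theorem, there is a bounded net $(s_\iota)$ in $E$ such that $\widehat{s_\iota}\to y^{**}$ weak$^*$. Choose $s_\iota^*\in S_0s_\iota$. Since $W$ and $g'$ are compact, we may pass to a subnet along which $s_\iota^*$ converges in norm. Then $\bra{s_\iota^*-y^*}{\widehat{s_\iota}-y^{**}}\to0$, which gives \eqref{QD}.
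\end{proof}

\begin{theorem}[Characterizations of finite dimensionality]\label{CHARthm}
For a nonzero separable Banach space $E$, {\rm(a)--(d)} are equivalent:
\par\noindent{\rm(a)}\enspace $E$ is finite dimensional.
\par\noindent{\rm(b)}\enspace For every maximally monotone $S\colon E\toto E^*$ with $D(S)=E$, there exist a monotone $T$ and a continuous convex $f\colon E\to\RR$ such that $S+T=\partial f$.
\par\noindent{\rm(c)}\enspace For every monotone $S\colon E\toto E^*$, the set on which $S$ is multivalued can be covered by countably many d.c.\ hypersurfaces.
\par\noindent{\rm(d)}\enspace Every $C^1$ function on $E$ whose derivative is the difference of two monotone maps is d.c.
\par\noindent
The equivalence persists if {\rm(b)} and {\rm(c)} are restricted to closed, monotone, quasidense $S$.
\end{theorem}
\begin{proof}
If (a) holds then (b), (c) and (d) follow from Theorem~\ref{OPENthm}, Theorem~\ref{SINGthm} and Corollary~\ref{DCcor}, respectively. Suppose that (a) fails, and let $S$ be as in Theorem~\ref{INFthm}. Then $S$ violates (c). It also violates (b), since $S+T=\partial f$ would imply that $\Sigma_1(S)\subset\Sigma_1(\partial f)$. Finally, let $(g,W)$ be as in Theorem~\ref{NOWHEREthm} with $F:=E$. Then $g'=\frac12(W+g')-\frac12(W-g')$, and so $g$ violates (d).
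\end{proof}

\begin{problem}
Theorem~\ref{INFthm} shows that, in infinite dimensions, the analog of Theorem~\ref{SINGthm} requires a class of hypersurfaces larger than the d.c.\ ones. Which class is it?
\end{problem}

\end{document}
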